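\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bz}{{\mathbf z}}

\begin{document}

\title[The sharp $L^2$ bound for a Kakeya type operator]
{A short proof of the sharp $L^2$ bound for a Kakeya type maximal operator in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demeter showed that the maximal average over unit segments pointing in $N$
arbitrary directions has norm $O(N^{1/4}\log N)$ on $L^2(\R^3)$. We give an
elementary proof of the optimal bound $O(N^{1/4})$. It uses Plancherel's theorem
and the intersection point of two random lines.
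\end{abstract}
\maketitle

\section{Introduction}

Given a set $\Sigma\subset S^{d-1}$ of $N$ directions and a function $F$ on
$\R^d$, put
$$M_0^\Sigma F(\bx)=\max_{\bv\in\Sigma}\Big|\int_{-1/2}^{1/2}F(\bx+t\bv)\,dt\Big|.$$
Each average is a contraction on $L^2$, so the $L^2$ norm of $M_0^\Sigma$ is at
most $N^{1/2}$. For $d=2$ the worst case is in fact of order $\sqrt{\log N}$, by
a theorem of Katz \cite{Ka}.

For $d=3$, Demeter \cite{Dem} obtained the bound $N^{1/4}\log N$ for all
$\Sigma$, and $N^{1/4}\sqrt{\log N}$ for $N^{-1/2}$ separated $\Sigma$. His proof
combines a decomposition of frequency space into annuli and tubes, a selection of
strips containing many directions, a planar maximal estimate, and the
Chang--Wilson--Wolff inequality. Di Plinio and Parissis reduced the logarithmic
loss by means of polynomial partitioning; see \cite[Theorem B]{DP1} and
\cite[Theorem F]{DP2}. Jongchon Kim \cite{Kim2} removed it for maximal $\delta$
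separated sets of directions, even when segments of all lengths are allowed.

We prove the following estimate, which contains both theorems of \cite{Dem}. We
do not know of an earlier proof of it for arbitrary $\Sigma$.

\begin{theorem}\label{main}
For every set $\Sigma\subset S^2$ of $N$ directions and every $F\in L^2(\R^3)$,
$$\|M_0^\Sigma F\|_2\lesssim N^{1/4}\|F\|_2,$$
with an absolute implicit constant.
\end{theorem}

A standard example shows that this cannot be improved. Let $\delta<1/4$, let
$\Sigma$ be a maximal $\delta$ separated set, so that $N\sim\delta^{-2}$, and let
$F$ be the indicator of the ball $\|\bx\|\le2\delta$. Then
$\|F\|_2\sim\delta^{3/2}$, while $M_0^\Sigma F(\bx)\ge\delta$ for
$\|\bx\|\le1/4$.

The idea of the proof is to let $F$ decide which directions are close to each
other. We represent directions by points of a plane, and in Section \ref{dist} we
use $|\widehat F|^2$ to define a random line in that plane. Two points which are
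rarely separated by this line give averages of $F$ which are close in $L^2$.
Section \ref{pack} limits the number of points which can be far apart in this
sense. As a result we can discard three quarters of the directions at a cost of
$O(N^{1/4})$, and Section \ref{pf} concludes by induction. We need no frequency
decomposition, no other maximal theorem and no polynomial partitioning.

The ingredients have a history. The induction is a chaining argument of
Rademacher--Menshov type. Arguments of this type, combined with a count of
crossings by hyperplanes, were applied to directional operators by Christ,
Duoandikoetxea and Rubio de Francia \cite{CDR} for directions on a curve, and by
Joonil Kim \cite{Kim1} for product sets. Closest to ours is the argument of
Jongchon Kim and Pramanik \cite{KP} for directional Hilbert transforms, where an
arbitrary set of directions is grouped by polynomial partitioning. Writing the
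multiplier of a single scale average as a superposition of jumps across
hyperplanes is also a known device; see the account in \cite[Section 1]{DP3}.
Lemma \ref{packing} and its proof are continuous versions of the packing argument
of Chazelle and Welzl \cite{CW,We}, from their construction of spanning trees
with low crossing number. What we add is the observation that this argument,
applied to a distribution of lines built from $\widehat F$, supplies the nets
needed for chaining. None of the results just mentioned is assumed below.

\section{A distance between directions}\label{dist}

We take our directions in the plane
$$\Pi=\{\bv=(v_1,v_2,v_3)\in\R^3:\ v_3=1\},$$
and work with the averages
$$T_\bv F(\bx)=\frac12\int_\R F(\bx+t\bv)e^{-|t|}\,dt.$$
With the unitary Fourier transform,
$$\widehat{T_\bv F}(\xi)=m(\bv\cdot\xi)\widehat F(\xi),\qquad m(s)=\frac1{1+s^2}.$$
We will only use that $0\le m\le1$ and $\int_\R|m'|=2$.

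Fix $F$ with $\|F\|_2=1$. Choose $(\xi,s)\in\R^3\times\R$ at random, with
probability density $\frac12|\widehat F(\xi)|^2|m'(s)|$, and let
$$\ell=\{\bv\in\Pi:\ \bv\cdot\xi=s\}.$$
Since $(\xi,s)$ has a density, any fixed nontrivial linear equation in $(\xi,s)$
holds with probability zero. Thus $\ell$ is almost surely a line, and
\begin{equation}\label{generic}
\begin{gathered}
\text{any fixed point of $\Pi$ almost surely lies off $\ell$,}\\
\text{any fixed line in $\Pi$ almost surely meets $\ell$ in exactly one point.}
\end{gathered}
\end{equation}
For $\bv,\bw\in\Pi$ define
$$\rho(\bv,\bw)=\Prob\big(\ell\text{ meets the segment }[\bv,\bw]\big).$$
The event in question is that $s$ belongs to the closed interval $J_\xi$ with
endpoints $\bv\cdot\xi$ and $\bw\cdot\xi$. The function $\rho$ is symmetric and
Borel measurable, and $\rho(\bv,\bv)=0$. It satisfies the triangle inequality,
because a line which meets one side of a triangle, degenerate or not, meets
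another side.

\begin{lemma}\label{close}
For all $\bv,\bw\in\Pi$ we have $\|T_\bv F-T_\bw F\|_2^2\le2\rho(\bv,\bw)$.
\end{lemma}

\begin{proof}
Since $0\le m\le1$,
$$|m(\bv\cdot\xi)-m(\bw\cdot\xi)|^2\le|m(\bv\cdot\xi)-m(\bw\cdot\xi)|
\le\int_{J_\xi}|m'(s)|\,ds.$$
Integrate against $|\widehat F(\xi)|^2d\xi$ and use Plancherel's theorem.
\end{proof}

\section{The size of a separated set}\label{pack}

We keep $F$, $\ell$ and $\rho$ as above.

\begin{lemma}\label{packing}
Let $0<r<1$. If $W\subset\Pi$ is finite and $\rho(\bv,\bw)>4r$ for all distinct
$\bv,\bw\in W$, then $\#W\le r^{-2}$.
\end{lemma}

\begin{proof}
We first show that for each fixed line $L\subset\Pi$ and each fixed $\bu\in L$,
\begin{equation}\label{step}
\Prob\big(\rho(\bu,\ell\cap L)\le r\big)\ge r.
\end{equation}
By \eqref{generic}, $\ell\cap L$ is a random point of $L$ whose distribution has
no atoms. Hence there is a closed segment $I\subset L$, centered at $\bu$, which
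$\ell$ meets with probability exactly $r$. Every $\bw\in I$ satisfies
$\rho(\bu,\bw)\le r$, since $[\bu,\bw]\subset I$. This gives \eqref{step}.

Now let $\ell'$ be an independent copy of $\ell$. By \eqref{generic},
$\bz=\ell\cap\ell'$ is almost surely a single point. Given $\bv\in W$, fix a line
$L\subset\Pi$ through $\bv$ and put $\by=\ell\cap L$. We travel from $\bv$ to
$\by$ along $L$, and then from $\by$ to $\bz$ along $\ell$. By \eqref{step},
$\rho(\bv,\by)\le r$ with probability at least $r$. Next, condition on $\ell$,
which determines $\by$. Applying \eqref{step} to the random line $\ell'$, the
fixed line $\ell$ and the point $\by$, we find that $\rho(\by,\bz)\le r$ with
conditional probability at least $r$. Therefore
$$\Prob\big(\rho(\bv,\bz)\le2r\big)\ge r^2.$$
The random point $\bz$ is the same for all $\bv\in W$, so the triangle inequality
shows that these events are pairwise disjoint. Thus $r^2\,\#W\le1$.
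\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

\begin{proposition}\label{chain}
Let $k\ge1$ be an integer, and let $V\subset\Pi$ have at most $4^k$ points. If
$\|F\|_2=1$, then
$$\big\|\max_{\bv\in V}|T_\bv F|\big\|_2\le14\cdot2^{k/2}.$$
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=1$ the left side is at most
$\sum_{\bv\in V}\|T_\bv F\|_2\le4$.

Let $k\ge2$ and $r=2^{1-k}$. Choose a maximal set $W\subset V$ whose distinct
points are at $\rho$ distance greater than $4r$. Lemma \ref{packing} gives
$\#W\le4^{k-1}$. By maximality, for each $\bv\in V$ there is $\bv'\in W$ with
$\rho(\bv,\bv')\le4r$, and then $\|T_\bv F-T_{\bv'}F\|_2^2\le8r$ by Lemma
\ref{close}. We have the pointwise inequality
$$\max_{\bv\in V}|T_\bv F|\le\max_{\bw\in W}|T_\bw F|
+\Big(\sum_{\bv\in V}|T_\bv F-T_{\bv'}F|^2\Big)^{1/2}.$$
Taking $L^2$ norms and applying the induction hypothesis to $W$,
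\begin{align*}
\big\|\max_{\bv\in V}|T_\bv F|\big\|_2
&\le14\cdot2^{(k-1)/2}+(4^k\cdot8r)^{1/2}\\
&=(7\sqrt2+4)\,2^{k/2}\le14\cdot2^{k/2}.\qedhere
\end{align*}
\end{proof}

To deduce Theorem \ref{main}, note that each unit vector has a coordinate of
absolute value at least $1/\sqrt3$. After splitting $\Sigma$ into three parts and
permuting coordinates, we may assume that $|v_3|\ge1/\sqrt3$ for all
$\bv\in\Sigma$. Then $\tilde\bv=\bv/v_3$ lies in $\Pi$, and
$$\int_{-1/2}^{1/2}|F(\bx+t\bv)|\,dt
=\frac1{|v_3|}\int_{-|v_3|/2}^{|v_3|/2}|F(\bx+t\tilde\bv)|\,dt
\le6\,T_{\tilde\bv}|F|(\bx).$$
Apply Proposition \ref{chain} to the function $|F|/\|F\|_2$ and the set
$V=\{\tilde\bv:\bv\in\Sigma\}$, with $4^{k-1}\le N<4^k$. Since
$2^{k/2}\le\sqrt2\,N^{1/4}$, the theorem follows. \qed

\section{Final remarks}

The same proof works in higher dimensions. It also applies to the directional
Hilbert transforms $H_\bv$, whose multipliers are
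$-i\operatorname{sgn}(\bv\cdot\xi)$. This removes the factor $N^\epsilon$ from
\cite[Theorem A]{DP1} in the case of the sphere, and from \cite[Theorem 1.1]{KP}.

\begin{theorem}
Let $d\ge3$ and let $\Sigma\subset S^{d-1}$ have $N$ elements. Then for every
$F\in L^2(\R^d)$,
$$\|M_0^\Sigma F\|_2+\big\|\max_{\bv\in\Sigma}|H_\bv F|\big\|_2
\lesssim_d N^{\frac{d-2}{2(d-1)}}\|F\|_2.$$
\end{theorem}

\begin{proof}
Put $n=d-1$ and $\Pi=\{v_d=1\}$. The construction of Section \ref{dist} now gives
a random hyperplane $\ell$ in $\Pi$. Properties \eqref{generic} and \eqref{step},
and Lemma \ref{close}, hold with the same proofs.

To extend Lemma \ref{packing}, take independent copies $\ell_1,\dots,\ell_n$ of
$\ell$. Given $\bv\in\Pi$, fix affine subspaces
$E_1\subset\dots\subset E_n=\Pi$ through $\bv$, with $\dim E_j=j$. Set
$\bz_0=\bv$ and
$$L_j=E_j\cap\ell_1\cap\dots\cap\ell_{j-1},\qquad
\bz_j=L_j\cap\ell_j\qquad(1\le j\le n).$$
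By \eqref{generic}, intersecting a fixed affine subspace of positive dimension
with $\ell$ almost surely lowers its dimension by exactly one. So $L_j$ is almost
surely a line, and $\bz_j$ a point. Moreover $\bz_{j-1}\in L_j$, and both are
determined by $\ell_1,\dots,\ell_{j-1}$. Successive conditioning and \eqref{step}
give
$$\Prob\big(\rho(\bv,\bz_n)\le nr\big)\ge r^n.$$
The point $\bz_n=\ell_1\cap\dots\cap\ell_n$ is the same for all $\bv$. Hence a
set with mutual distances greater than $2nr$ has at most $r^{-n}$ points.

With $r=2^{1-k}$, the argument of Proposition \ref{chain} now passes from
$2^{nk}$ directions to $2^{n(k-1)}$ directions at the cost
$$(2^{nk}\cdot4nr)^{1/2}=\sqrt{8n}\;2^{k(n-1)/2}.$$
Since $n\ge2$, these costs grow geometrically in $k$, and their sum over
$2^{n(k-1)}\le N$ is $O_n(N^{(n-1)/(2n)})$. The passage to $M_0^\Sigma$ is as in
Section \ref{pf}, with $\Sigma$ split into $d$ parts.

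For $H_\bv$, multiplying $\bv$ by a nonzero scalar leaves $|H_\bv F|$ unchanged,
so we may again work in $\Pi$. Choose $\xi$ with density $|\widehat F|^2$ and take
$s=0$. Then \eqref{generic} still holds, because $\mathbf0\notin\Pi$, and
Plancherel's theorem gives $\|H_\bv F-H_\bw F\|_2^2=4\rho(\bv,\bw)$. This replaces
Lemma \ref{close}, and the rest of the argument changes only in its constants.
\end{proof}

When $d=2$ every step of the induction costs the same amount, so the argument
gives $\log N$ and does not recover the bound $\sqrt{\log N}$ of \cite{Ka}. Nor
does it cover the maximal average over segments of all lengths, since Lemma
\ref{close} concerns one multiplier for each direction. For that larger operator
in $\R^3$, Di Plinio and Parissis \cite{DP3} have proved the bound
$N^{1/4}(\log N)^{O(1)}$.

\end{document}
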